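\documentclass[12pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[colorlinks,citecolor=blue]{hyperref}
\allowdisplaybreaks
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{problem}[theorem]{Problem}
\newtheorem{theoremA}{Theorem}
\renewcommand{\thetheoremA}{\Alph{theoremA}}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Sn}{\mathbb S^{n-1}}
\newcommand{\Q}{\mathcal Q}
\newcommand{\N}{\mathcal N}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title[Singular integrals with rough variable kernels]{On the optimal size conditions for singular integrals with rough variable kernels}
\author{Claude}
\date{Autonomous unpublished manuscript}

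\begin{abstract}
Let $n\ge2$, $1<p<\infty$ and $q_p=(n-1)p'/n$. Let $T_\Omega$ be the singular integral on $\R^n$ with variable kernel $\Omega(x,y/|y|)|y|^{-n}$. We show that a uniform bound for $\Omega(x,\cdot)$ in $L^q(\Sn)$ implies the $L^p$ boundedness of $T_\Omega$ if and only if
\[
q>\max\{1,q_p\}.
\]
This settles a problem of Calder\'on and Zygmund. We also prove the mixed norm conjecture of Christ, Duoandikoetxea and Rubio de Francia for the directional maximal function and Hilbert transform.

For $1<p<n$ we determine what happens at the critical exponent. The weak type $(p,p)$ holds for kernels in $L^{q_p}$, and it holds for the Lorentz space $L^{q_p,w}$ exactly when $w<p'$. The strong type holds for an Orlicz space $L^\Phi$ exactly when
\[
\int_1^\infty\bigl(t^{-1/q_p}\Phi^{-1}(t)\bigr)^p\,\frac{dt}t<\infty .
\]
A corresponding criterion is given for block spaces. The proofs use the recently established Kakeya maximal estimate, whose $\eps$-loss we remove from the sum over all scales.
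\end{abstract}

\maketitle

\section{Introduction}

Let $n\ge2$, let $\sigma$ be the normalized surface measure on $\Sn$, and write $y'=y/|y|$. A \emph{variable kernel} is a measurable function $\Omega$ on $\R^n\times\Sn$ with $\Omega(x,\cdot)\in L^1(\Sn)$ for every $x$. For a bounded function $f$ with compact support, put
\begin{align*}
M_\Omega f(x)&=\sup_{R>0}R^{-n}\int_{|y|<R}|\Omega(x,y')f(x-y)|\,dy,\\
T^*_\Omega f(x)&=\sup_{\eps>0}\Big|\int_{|y|>\eps}\frac{\Omega(x,y')}{|y|^n}f(x-y)\,dy\Big|.
\end{align*}
For $f\in C_c^\infty(\R^n)$, let $T_\Omega f(x)$ be the limit of the last integral as $\eps\to0$. Whenever $T_\Omega$ or $T_\Omega^*$ is considered, we assume that
\[
\int_{\Sn}\Omega(x,\theta)\,d\sigma(\theta)=0\qquad\text{for all }x .
\]
No regularity is assumed in either variable. For a function space $X$ on $\Sn$, set
\[
\|\Omega\|_{L^\infty\times X}=\operatorname*{ess\,sup}_{x\in\R^n}\|\Omega(x,\cdot)\|_X .
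\]

\begin{definition}[Admissible space]
Let $S_\Omega$ denote one of $T_\Omega$, $T_\Omega^*$ and $M_\Omega$. The space $X$ is \emph{$p$-admissible} for $S_\Omega$ if there is a constant $C$ such that
\[
\|S_\Omega f\|_{L^p(\R^n)}\le C\|\Omega\|_{L^\infty\times X}\|f\|_{L^p(\R^n)}
\]
for all $\Omega$ and $f$ as above. It is \emph{weakly $p$-admissible} if this holds with $L^{p,\infty}(\R^n)$ on the left.
\end{definition}

A basic question about rough operators is how large the class of kernels can be. If $\Omega$ does not depend on $x$, then $L\log^+\!L(\Sn)$ suffices for all $1<p<\infty$ by \cite{CZ56}, and $L^1(\Sn)$ does not suffice for $T_\Omega$ by \cite{WeZ65}. The block spaces of \cite{LTW89} were long used as an alternative scale. Chen, Ji, Wang and Wu \cite{CJWW} recently proved that the spaces $B_q^{0,v}$ lie strictly inside the corresponding Orlicz spaces. For variable kernels the answer depends on $p$, and it has been incomplete even in the Lebesgue scale.

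In 1956, Calder\'on and Zygmund obtained the following result by the method of rotations.

\begin{theoremA}[{\cite[Theorem 2]{CZ56}}]\label{thA}
For $1<p<\infty$, the space $L^{p'}(\Sn)$ is $p$-admissible for $T_\Omega^*$.
\end{theoremA}

The exponent $p'$ is not optimal. Define
\begin{equation}\label{exponents}
q_p=\frac{(n-1)p'}{n},\qquad\text{and}\qquad r_p=q_p'=\frac{(n-1)p}{n-p}\quad\text{if }1<p<n .
\end{equation}
Thus $q_p>1$ exactly when $p<n$, and in that case $1+(n-1)/r_p=n/p$. Testing on a bump function shows that $q>q_p$ is necessary for $L^q(\Sn)$ to be $p$-admissible. Sufficiency was proved by Calder\'on and Zygmund for $p=2$ in \cite{CZ55} and for $1<p\le2$ in \cite{CZ78}; see Cowling and Mauceri \cite{CM85} for maximal functions. In 1986, Christ, Duoandikoetxea and Rubio de Francia extended the range.

\begin{theoremA}[\cite{CZ78,CDR86}]\label{thB}
If $1<p\le\max\{2,(n+1)/2\}$ and $q>q_p$, then $L^q(\Sn)$ is $p$-admissible for $T_\Omega$.
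\end{theoremA}

For $n\ge3$ and larger $p$, interpolation between Theorems \ref{thA} and \ref{thB} does not reach the necessary condition. This leaves the following problem.

\begin{problem}\label{pro}
Let $1<p<\infty$. Is $L^q(\Sn)$ $p$-admissible whenever $q>\max\{1,q_p\}$? Which estimates hold at the critical exponent $q_p$?
\end{problem}

The obstacle, already recognized in \cite{CDR86}, was the Kakeya problem. For $0<\delta<1/2$, a $\delta$-tube is a cylinder of length $1$ and radius $\delta$. Let $K_\delta f(\theta)$ be the supremum of the averages of $|f|$ over the $\delta$-tubes parallel to $\theta$. Let $N_\delta f(x)$ be the corresponding supremum over the $\delta$-tubes centered at $x$.

\begin{theoremA}[Kakeya and Nikodym maximal estimates]\label{thC}
For every $n\ge2$ and $\eps>0$,
\[
\|K_\delta f\|_{L^n(\Sn)}+\|N_\delta f\|_{L^n(\R^n)}\le C_{n,\eps}\,\delta^{-\eps}\|f\|_{L^n(\R^n)},\qquad 0<\delta<1/2 .
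\]
\end{theoremA}

The two estimates are equivalent by a theorem of Tao \cite{Tao99}. The case $n=2$ is due to C\'ordoba \cite{Cor77}. The case $n=3$ is proved in \cite{OA1}, following the solution of the Kakeya set conjecture in $\R^3$ by Wang and Zahl \cite{WZ25}. In all dimensions, Theorem \ref{thC} follows from the proof in \cite{OA2} of Sogge's local smoothing conjecture, through well-known implications (see \cite{Sog91,Bou91,Tao99}).

Theorem \ref{thC} concerns positive averages at a single scale, and it loses a power of $\delta$. Problem \ref{pro} involves infinitely many scales, and at the critical exponent no loss can be afforded.

\subsection{Main results}

The first theorem answers the first question of Problem \ref{pro}.

\begin{theorem}\label{thm-range}
Let $n\ge2$, $1<p<\infty$ and $1\le q\le\infty$. For each of $T_\Omega$, $T_\Omega^*$ and $M_\Omega$, the space $L^q(\Sn)$ is $p$-admissible if and only if
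\[
q>\max\{1,q_p\}.
\]
\end{theorem}

We deduce this from an estimate at the critical exponent itself.

\begin{theorem}\label{thm-weak}
Let $1<p<n$.
\begin{enumerate}
\item If $1\le w<p'$, then the Lorentz space $L^{q_p,w}(\Sn)$ is weakly $p$-admissible for $T_\Omega$, $T^*_\Omega$ and $M_\Omega$. In particular, so is $L^{q_p}(\Sn)$.
\item If $p'\le w\le\infty$, then $L^{q_p,w}(\Sn)$ is not weakly $p$-admissible for $T_\Omega$ or $T_\Omega^*$.
\end{enumerate}
\end{theorem}

For the strong type there is a complete description of the admissible Orlicz spaces. By a Young function we mean a convex, strictly increasing function $\Phi:[0,\infty)\to[0,\infty)$ with $\Phi(0)=0$. The space $L^\Phi(\Sn)$ carries the Luxemburg norm.

\begin{theorem}\label{thm-orlicz}
Let $1<p<n$ and let $\Phi$ be a Young function. For each of $T_\Omega$, $T_\Omega^*$ and $M_\Omega$, the space $L^\Phi(\Sn)$ is $p$-admissible if and only if
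\begin{equation}\label{dini}
\int_1^\infty\Big(\frac{\Phi^{-1}(t)}{t^{1/q_p}}\Big)^p\,\frac{dt}{t}<\infty .
\end{equation}
In particular, $L^{q_p}(\log^+\!L)^a(\Sn)$ is $p$-admissible if and only if $a>q_p/p$.
\end{theorem}

\begin{remark}
For $n\ge3$ the positive results rest on Theorem \ref{thC}, and hence on the preprints \cite{OA1,OA2}. We use it only in Lemma \ref{lem-rich}. This dependence cannot be avoided, since Theorem \ref{thm-range} implies Theorem \ref{thC}; see Remark \ref{rem-converse}.
\end{remark}

\begin{remark}
For $p\ge n$ we do not determine the admissible Orlicz spaces lying between $L^1$ and $\bigcup_{q>1}L^q$. This would require finer information on $N_\delta$ than Theorem \ref{thC} provides.
\end{remark}

\subsection{Directional operators and block spaces}

For $x\in\R^n$ and $\theta\in\Sn$, let
\[
Mf(x,\theta)=\sup_{R>0}\frac1R\int_0^R|f(x-t\theta)|\,dt,\qquad
H^*f(x,\theta)=\sup_{\eps>0}\Big|\int_{|t|>\eps}f(x-t\theta)\frac{dt}t\Big| .
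\]
In a mixed norm $L^p(Y)$, the norm of $Y$ is taken first, in the variable $\theta$. Part (1) below is the estimate conjectured in \cite{CDR86}, and part (2) is its endpoint.

\begin{theorem}\label{thm-mixed}
Let $n\ge2$.
\begin{enumerate}
\item If $1<p<\infty$, $1\le\rho<\infty$ and $(n-1)/\rho>n/p-1$, then
\[
\|Mf\|_{L^p(L^\rho)}+\|H^*f\|_{L^p(L^\rho)}\le C\|f\|_p .
\]
\item If $1<p<n$ and $p<u\le\infty$, then
\[
\|Mf\|_{L^{p,\infty}(L^{r_p,u})}+\|H^*f\|_{L^{p,\infty}(L^{r_p,u})}\le C\|f\|_p .
\]
\end{enumerate}
\end{theorem}

Let $1<\tau\le\infty$. A $\tau$-block is a function $a$ supported in a cap $B\subset\Sn$ with $\|a\|_\tau\le\sigma(B)^{-1/\tau'}$. For $\kappa>0$ and $v>-1$, the block space $B_\tau^{\kappa,v}(\Sn)$ of \cite{LTW89,CJWW} consists of the sums $\sum_ic_ia_i$ of $\tau$-blocks, on caps $B_i$, for which
\[
\sum_i|c_i|\,\sigma(B_i)^{-\kappa}\Big(\log\frac e{\sigma(B_i)}\Big)^v<\infty .
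\]
The infimum of these sums is an equivalent norm.

\begin{theorem}\label{thm-block}
Let $1<p<n$, $q_p<\tau\le\infty$, $\kappa>0$ and $v>-1$. For each of $T_\Omega$, $T_\Omega^*$ and $M_\Omega$, the space $B_\tau^{\kappa,v}(\Sn)$ is $p$-admissible if and only if either $\kappa>1/r_p$, or $\kappa=1/r_p$ and $v>1/p$.
\end{theorem}

All the positive results come from Proposition \ref{key}. It concerns a sum of atoms of arbitrary sizes, each viewed from $2^s$ times its own size. We first estimate its level sets, for an open set of exponents, with a loss that is polynomial in $s$. Openness absorbs the loss unless the level set resembles that of a few atoms. In that remaining case, a typical point sees no two atoms of very different sizes in the same direction. The sum over scales then reduces to a supremum, which can be estimated without loss.

Several of the tools are classical. Grouping cubes by relative scale and using $L^2$ estimates goes back to C.~Fefferman \cite{Fef70} and Christ \cite{Chr88}. The summation at a critical exponent is in the spirit of Bourgain \cite{Bou85} and of Heo, Nazarov and Seeger \cite{HNS11}. Lemma \ref{lem-rich} is a simple instance of $\eps$-removal, an idea developed in \cite{Tao99}. Krause and Lacey \cite{KL20} treated maximal truncations by the Rademacher--Menshov argument over generations of cubes. Exponential martingale estimates were used for finite families of operators in \cite{GHS06,Dem10}.

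In Section \ref{sec2} we prove Proposition \ref{key}. Section \ref{sec3} contains the proofs of Theorems \ref{thm-weak} and \ref{thm-mixed}. Theorems \ref{thm-orlicz}, \ref{thm-range} and \ref{thm-block} are proved in Sections \ref{sec4}, \ref{sec5} and \ref{sec6}.

\medskip
\noindent\textbf{Notation.}
The conjugate exponent of $p$ is $p'$. The side length and center of a cube $Q$ are $\ell(Q)$ and $c_Q$. We write $A\lesssim B$ for $A\le CB$, where $C$ depends only on the dimension, the exponents and the fixed auxiliary functions. We write $A\approx B$ if also $B\lesssim A$.

\section{An estimate for sums of atoms}\label{sec2}

Fix $0\le\phi\in C_c^\infty((1/2,2))$ with $\sum_{k\in\Z}\phi(2^{-k}t)=1$ for $t>0$, and set
\[
A_kf(x,\theta)=\int_0^\infty f(x-t\theta)\,\phi(2^{-k}t)\,\frac{dt}t .
\]
Fix an integer $s_0$ with $2^{s_0}\ge100\sqrt n$.

Throughout this section, $s\ge s_0$ is an integer and $\Q$ is a family of disjoint dyadic cubes whose union $E$ is bounded. For each $Q\in\Q$ we are given a function $a_Q$ with
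\[
|a_Q|\le\chi_Q,\qquad\int a_Q=0 .
\]
Define $k(Q)$ by $2^{k(Q)}=2^s\ell(Q)$, and put
\[
u_Q=A_{k(Q)}a_Q,\qquad
U=\sup_{k\in\Z}\Big|\sum_{k(Q)\ge k}u_Q\Big|,\qquad
V=\sup_{k\in\Z}\Big|\sum_{k(Q)=k}u_Q\Big| .
\]
For a function $G\ge0$ on $\R^n\times\Sn$ and $\lambda,\mu>0$, let
\[
D_G(\lambda,\mu)=\Big\{x\in\R^n:\ \sigma\{\theta:G(x,\theta)>\lambda2^{-s}\}>\mu2^{-s(n-1)}\Big\}.
\]
Finally, let
\[
\Delta=\{(\alpha,\beta):\ 0<\beta<1,\ 0<\alpha<n-(n-2)\beta\}.
\]
This is the open quadrilateral with vertices $(0,0)$, $(0,1)$, $(2,1)$ and $(n,0)$.

\begin{proposition}\label{key}
There is a set $Z\subset\R^n$ with $|Z|\lesssim2^{-s}|E|$ such that, for every $(\alpha,\beta)\in\Delta$,
\begin{equation}\label{keyest}
|D_U(\lambda,\mu)\setminus Z|\le C_{\alpha,\beta}\,2^{sn}|E|\,\lambda^{-\alpha}\mu^{-\beta},\qquad\lambda,\mu>0 .
\end{equation}
The constant does not depend on $s$, $\Q$ or the functions $a_Q$.
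\end{proposition}

We begin with the elementary size information. We have $|u_Q|\lesssim2^{-s}$. If $u_Q(x,\theta)\ne0$, then $x\in B(c_Q,2^{k(Q)+2})$ and $|\theta-(x-c_Q)'|\lesssim2^{-s}$. By the one-third trick, this ball is contained in a cube $R_Q$ of side $2^{k(Q)+5}$ from one of $3^n$ fixed dyadic grids. Set
\[
\N=\sum_{Q\in\Q}\chi_{3R_Q},\qquad Z=\{\N>2^{s(n+1)}\}.
\]
Then $\|\N\|_1\lesssim2^{sn}|E|$, so $|Z|\lesssim2^{-s}|E|$. For $G=U$ or $G=V$,
\begin{equation}\label{size}
G(x,\theta)\lesssim2^{-s}\N(x),\qquad\sigma\{\theta:G(x,\theta)\ne0\}\lesssim2^{-s(n-1)}\N(x).
\end{equation}
Since $\N$ is integer valued, it follows that
\begin{equation}\label{trivial}
|D_U(\lambda,\mu)|+|D_V(\lambda,\mu)|\lesssim2^{sn}|E|\min\{1,\mu^{-1}\}.
\end{equation}
This accounts for the vertices $(0,0)$ and $(0,1)$. The next two subsections treat the other vertices.

\subsection{The $L^2$ estimates}

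\begin{lemma}\label{lem-L2}
For all $\lambda,\mu>0$,
\[
|D_V(\lambda,\mu)|+s^{-2}|D_U(\lambda,\mu)\setminus Z|\lesssim2^{sn}|E|\,\lambda^{-2}\mu^{-1}.
\]
\end{lemma}

\begin{proof}
Norms and inner products are taken in $L^2(dx\,d\sigma)$. We first show that, for every subfamily $\Q'\subset\Q$,
\begin{equation}\label{orth}
\Big\|\sum_{Q\in\Q'}u_Q\Big\|_2^2\lesssim2^{-s}\sum_{Q\in\Q'}|Q| .
\end{equation}
Let $k=k(Q)\le k'=k(Q')$ and $\phi_k(t)=\phi(2^{-k}t)/t$. Polar coordinates give
\[
\langle u_Q,u_{Q'}\rangle=\iint a_Q(y)\overline{a_{Q'}(z)}\,K(y-z)\,dy\,dz,
\]
where
\[
K(y)=c_n|y|^{1-n}\bigl(\psi(|y|)+\psi(-|y|)\bigr),\qquad\psi(h)=\int\phi_k(t)\phi_{k'}(t-h)\,dt .
\]
The function $\psi$ is supported in $|h|\le2^{k'+2}$, and $|\psi^{(j)}|\lesssim2^{-k'(j+1)}$ for $j\le2$. Hence
\[
|K(y)|\lesssim2^{-k'}|y|^{1-n},\qquad|\nabla^2K(y)|\lesssim2^{-k'}|y|^{-n-1}.
\]

Suppose that $k'<k+4$. For nearby cubes we use the first bound. For distant cubes we use the second bound and the cancellation of both atoms. This gives
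\[
|\langle u_Q,u_{Q'}\rangle|\lesssim\frac{2^{-k}\ell(Q)^2|Q||Q'|}{(\ell(Q)+|c_Q-c_{Q'}|)^{n+1}} .
\]
The sum over these $Q'$ is $\lesssim2^{-k}\ell(Q)|Q|=2^{-s}|Q|$.

Suppose that $k'\ge k+4$. Then $K$ is supported where $|y|\approx2^{k'}$. So the inner product vanishes unless $|c_Q-c_{Q'}|\lesssim2^{k'}$, and
\[
|\langle u_Q,u_{Q'}\rangle|\lesssim2^{-k'(n+2)}\ell(Q)\ell(Q')|Q||Q'| .
\]
For fixed $k'$, the sum over $Q'$ is $\lesssim2^{-2s}2^{k-k'}|Q|$. Summing over $k'$ and $Q$ proves \eqref{orth}.

Applying \eqref{orth} at each scale, we get $\|V\|_2^2\lesssim2^{-s}|E|$.

To estimate $U$, we split $\Q$ into $3^n$ families, and may thus assume that all $R_Q$ belong to one grid. Let $\nu(Q)$ be the number of $Q'\in\Q$ with $R_{Q'}\supsetneq R_Q$. Fix $x\notin Z$. The cubes $R_Q$ containing $x$ are nested. Among the corresponding $Q$, the number $\nu(Q)$ is a strictly decreasing function of $k(Q)$, and $\nu(Q)<2^{s(n+1)}$. Hence
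\[
U(x,\theta)\le\max_{m\le2^{s(n+1)}}\Big|\sum_{\nu(Q)<m}u_Q(x,\theta)\Big| .
\]
Each interval $[0,m)$ is a disjoint union of dyadic intervals of distinct lengths. The right side is therefore at most
\[
\sum_{i=0}^{s(n+1)}\Big(\sum_{I\text{ dyadic},\,|I|=2^i}\Big|\sum_{\nu(Q)\in I}u_Q(x,\theta)\Big|^2\Big)^{1/2}.
\]
By \eqref{orth}, $\|\chi_{\R^n\setminus Z}\,U\|_2^2\lesssim s^22^{-s}|E|$. Both assertions now follow from Chebyshev's inequality.
\end{proof}

\subsection{The Kakeya estimates}

The point of the next lemma is that the power of $L$ is exactly $n$.

\begin{lemma}\label{lem-rich}
Let $0<\alpha<n$, $C_0\ge1$, $L\ge1$ and $\lambda>0$. Let $P\subset\R^n$ be a finite $1$-separated set. Let $W$ be the set of $x$ such that, for some $\theta$, at least $\lambda$ points of $P$ lie within distance $C_0$ of $\{x+t\theta:|t|\le L\}$. Then
\[
|W|\le C(n,\alpha,C_0)\,L^n\lambda^{-\alpha}\,\#P .
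\]
\end{lemma}

\begin{proof}
Clearly $|W|\lesssim L^n\#P$, so we may assume that $\lambda$ is large. Put $\eps=(n-\alpha)/(4n+1)$. Let $F$ be the indicator function of the $1/2$-neighborhood of $P$. Every $x\in W$ is the center of a tube of radius $C_0+1$ and length $2(L+C_0+1)$ on which $F$ has average $\gtrsim\lambda/L$. The rescaled Nikodym estimate in Theorem \ref{thC} gives
\[
|W|\lesssim L^{\eps}(L/\lambda)^n\,\#P .
\]
This proves the lemma if $L\le\lambda^{4n+1}$.

Assume now that $L>\lambda^{4n+1}$. Tile $\R^n$ by cubes of side $L$. By bounded overlap, it suffices to bound $|W\cap S|$ for one such cube $S$, with $P$ contained in a fixed dilate of $S$. If $\#P\ge\lambda^n$, the bound $|S|=L^n$ is enough. So let $\#P<\lambda^n$, and put $R=\lambda^{2n}$.

Consider first those $x\in W\cap S$ whose segment passes within distance $C_0$ of two points of $P$ that are at least $R$ apart. Such an $x$ lies within distance $O(L/R)$ of the line through these two points. The set of all such $x$ has measure
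\[
\lesssim(\#P)^2L^nR^{1-n}\le L^n\lambda^{-n}\,\#P .
\]

For each remaining $x$, the $\lambda$ points have mutual distances less than $R$. Let $\{z_i\}$ be a maximal $R$-separated subset of $\R^n$, and let $P_i=P\cap B(z_i,2R)$. Then the $\lambda$ points lie in a single $P_i$, and $\sum_i\#P_i\lesssim\#P$.

For a large constant $C_1$, let $\Theta_i$ be the set of directions of lines that pass within distance $C_1$ of at least $\lambda$ points of $P_i$. The Kakeya estimate in Theorem \ref{thC}, for tubes of length comparable to $R$, gives
\[
\sigma(\Theta_i)\lesssim R^\eps\lambda^{-n}\,\#P_i\le\lambda^{-\alpha}\,\#P_i .
\]
If $|x-z_i|\ge R^2$, then the line associated with $x$ makes an angle $O(1/R)$ with $x-z_i$. Rotate it, about its point nearest to $z_i$, until it is parallel to $x-z_i$. Its part in $B(z_i,3R)$ moves by $O(1)$, and so $(x-z_i)'\in\Theta_i$. The points $x$ associated with a nonempty $P_i$ therefore form a set of measure
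\[
\lesssim R^{2n}+L^n\sigma(\Theta_i)\lesssim L^n\lambda^{-\alpha}\,\#P_i ,
\]
because $R^{2n}\le L^n\lambda^{-n}$. Summing over $i$ completes the proof.
\end{proof}

\begin{lemma}\label{lem-Ln}
Let $0<\alpha<n$. For all $\lambda,\mu>0$,
\[
|D_V(\lambda,\mu)|+s^{-2n}|D_U(\lambda,\mu)\setminus Z|\lesssim2^{sn}|E|\,\lambda^{-\alpha}.
\]
\end{lemma}

\begin{proof}
Let $\Theta$ be a maximal $2^{-s}$-separated subset of $\Sn$. Let $E_j$ be the union of the cubes in $\Q$ of side $2^j$, and let $c_j(x)$ be the center of the dyadic cube of side $2^j$ containing $x$. For $\theta\in\Theta$, let $Y_j(x,\theta)$ be the number of $Q\in\Q$ of side $2^j$ whose center is within distance $(\sqrt n+2)2^j$ of the segment
\[
\{c_j(x)-t\theta:\ 0\le t\le2^{j+s+1}\}.
\]
Put $Y^*(x)=\sup_{j,\theta}Y_j(x,\theta)$. For every $\omega\in\Sn$,
\begin{equation}\label{UVY}
V(x,\omega)\lesssim2^{-s}Y^*(x),\qquad U(x,\omega)\lesssim2^{-s}\max_{\theta\in\Theta}\sum_jY_j(x,\theta).
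\end{equation}
Apply Lemma \ref{lem-rich}, rescaled by $2^j$ and with $L=2^{s+1}$, and sum over $j$. We obtain
\begin{equation}\label{Ystar}
|\{Y^*>\gamma\}|\lesssim2^{sn}|E|\,\gamma^{-\alpha},\qquad\gamma>0 .
\end{equation}
This proves the estimate for $V$.

We turn to the sum over $j$. The function $Y_j(\cdot,\theta)$ is constant on dyadic cubes of side $2^j$, and each $Q$ is counted on a set of measure $\lesssim2^s|Q|$. Hence the average of $Y_j(\cdot,\theta)$ over a dyadic cube $R$ of side $2^{j+s}$ is at most
\[
d_j(x):=C2^s\,\frac{|E_j\cap CR|}{|R|},\qquad x\in R,
\]
where $C$ is a dimensional constant. The function $d_j$ does not depend on $\theta$, and
\begin{equation}\label{dsupp}
\sum_j|\{d_j\ne0\}|\lesssim2^{sn}|E| .
\end{equation}
For $h\ge0$ we have $\int h\sum_jd_j\lesssim2^s\int_EM_{\rm HL}h$, where $M_{\rm HL}$ is the Hardy--Littlewood maximal operator. By duality $\|\sum_jd_j\|_n\lesssim2^s|E|^{1/n}$, and so
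\begin{equation}\label{dsum}
\Big|\Big\{\sum_jd_j>\gamma\Big\}\Big|\lesssim2^{sn}|E|\,\gamma^{-\alpha},\qquad\gamma\ge1 .
\end{equation}

Fix $\gamma\ge1$, a direction $\theta\in\Theta$ and a residue class modulo $s$. Choose $j_0$ in this class so large that $E_j=\varnothing$ for $j\ge j_0$. Put $j_i=j_0-is$, and let $\mathcal F_i$ be generated by the dyadic cubes of side $2^{j_i}$. For $i\ge1$, the set $G_i=\{d_{j_1}+\dots+d_{j_i}\le\gamma\}$ belongs to $\mathcal F_{i-1}$. Define
\[
y_i=\chi_{G_i}\min\{1,Y_{j_i}(\cdot,\theta)/\gamma\},\qquad e_i=\chi_{G_i}\,d_{j_i}/\gamma .
\]
Then $y_i$ is $\mathcal F_i$-measurable, $e_i$ is $\mathcal F_{i-1}$-measurable, and $\sum_ie_i\le1$. Since $\exp y\le1+2y$ on $[0,1]$,
\[
\mathbb E(\exp y_i\mid\mathcal F_{i-1})\le\exp(2e_i).
\]
Thus $\exp\sum_{i\le m}(y_i-2e_i)$ is a supermartingale.

Consider the maximal cubes among the atoms of the $\mathcal F_{i-1}$ on which $d_{j_i}\ne0$, for $i\ge1$. Outside them, all $y_i$ vanish. On each of them, the average of $\exp\sum_iy_i$ is at most $e^2$. By \eqref{dsupp}, for any constant $C_2$,
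\[
\Big|\Big\{\sum_iy_i>C_2s\Big\}\Big|\lesssim e^{-C_2s}\,2^{sn}|E| .
\]
There are $O(s2^{s(n-1)})$ choices of direction and residue class. If $C_2=C_2(n)$ is large, the union $Z_\gamma$ of all these sets satisfies
\begin{equation}\label{Zgamma}
|Z_\gamma|\lesssim2^{-sn(n+1)}\,2^{sn}|E| .
\end{equation}
Suppose that $x\notin Z_\gamma$, $Y^*(x)\le\gamma$ and $\sum_jd_j(x)\le\gamma$. Then $\sum_jY_j(x,\theta)\le C_2s^2\gamma$ for all $\theta\in\Theta$. By \eqref{UVY}, $U(x,\cdot)\le C_3s^2\gamma2^{-s}$ for a constant $C_3$.

If $\lambda\le C_3s^2$, the desired estimate follows from \eqref{trivial}. By \eqref{size}, the set $D_U(\lambda,\mu)\setminus Z$ is empty unless $\lambda\lesssim2^{s(n+1)}$. In the remaining range, take $\gamma=\lambda/(C_3s^2)$ and add \eqref{Ystar}, \eqref{dsum} and \eqref{Zgamma}.
\end{proof}

\subsection{Proof of Proposition \ref{key}}

The last ingredient says that atoms of different sizes are rarely seen in the same direction.

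\begin{lemma}\label{lem-align}
There is a set $Z'$ with $|Z'|\lesssim2^{-s/2}\,2^{sn}|E|$ such that $U(x,\theta)\le4V(x,\theta)$ for all $x\notin Z'$ and all $\theta$.
\end{lemma}

\begin{proof}
The set $\{\N>2^{s/2}\}$ has the required measure, and we include it in $Z'$. For $Q\in\Q$, let
\[
\mathcal A(Q)=\{Q'\in\Q:\ k(Q')\ge k(Q)+4,\ R_{Q'}\cap R_Q\ne\varnothing\}.
\]
Every $Q'\in\mathcal A(Q)$ satisfies $R_Q\subset3R_{Q'}$. Hence $\#\mathcal A(Q)\le\N(x)$ for all $x\in R_Q$.

Suppose that $\N(x)\le2^{s/2}$, that $k(Q')\ge k(Q)+4$, and that $u_Q(x,\theta)u_{Q'}(x,\theta)\ne0$ for some $\theta$. Then $Q'\in\mathcal A(Q)$ and $\#\mathcal A(Q)\le2^{s/2}$. There are $t\le2^{k(Q)+1}$ and $t'\ge2^{k(Q')-1}$ with $x-t\theta\in Q$ and $x-t'\theta\in Q'$. Since $t'-t\ge2^{k(Q')-2}$, the direction $\theta$ is within $O(2^{-s})$ of $(c_Q-c_{Q'})'$. Consequently $x$ lies in a tube, determined by $Q$ and $Q'$, of length $O(2^s\ell(Q))$ and radius $O(\ell(Q))$.

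Add these tubes to $Z'$, for all $Q$ with $\#\mathcal A(Q)\le2^{s/2}$ and all $Q'\in\mathcal A(Q)$. Their total measure is
\[
\lesssim2^{s/2}2^s|E|\le2^{-s/2}\,2^{sn}|E| .
\]
For $x\notin Z'$ and any $\theta$, the cubes with $u_Q(x,\theta)\ne0$ have at most four different sizes. This proves the lemma.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Every point of $\Delta$ is a convex combination of $(0,0)$, $(0,1)$, $(2,1)$ and $(\alpha_0,0)$ for some $0<\alpha_0<n$. Taking geometric means of \eqref{trivial} and the estimates in Lemmas \ref{lem-L2} and \ref{lem-Ln}, we obtain
\begin{equation}\label{lossy}
|D_V(\lambda,\mu)|+s^{-2n}|D_U(\lambda,\mu)\setminus Z|\lesssim2^{sn}|E|\,\lambda^{-\alpha}\mu^{-\beta},\qquad(\alpha,\beta)\in\Delta .
\end{equation}
Fix $(\alpha,\beta)\in\Delta$, and choose $c>0$ so that the four points $(\alpha\pm c,\beta\pm c)$ belong to $\Delta$. Put $\Lambda=\max\{\lambda,\lambda^{-1},\mu,\mu^{-1}\}$.

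\smallskip
\textbf{Case 1: $\Lambda\ge2^{s/(2n+2)}$.}
Applying \eqref{lossy} at the best of these four points gives
\[
|D_U(\lambda,\mu)\setminus Z|\lesssim s^{2n}\Lambda^{-c}\,2^{sn}|E|\,\lambda^{-\alpha}\mu^{-\beta}.
\]
Since $s^{2n}\Lambda^{-c}\lesssim1$, this is \eqref{keyest}.

\smallskip
\textbf{Case 2: $\Lambda<2^{s/(2n+2)}$.}
Now $\lambda^{-\alpha}\mu^{-\beta}\ge\Lambda^{-n-1}\ge2^{-s/2}$. By Lemma \ref{lem-align},
\[
|D_U(\lambda,\mu)|\le|Z'|+|D_V(\lambda/4,\mu)| ,
\]
and both terms are bounded by the right side of \eqref{keyest}.
\end{proof}

\section{Proof of Theorems \ref{thm-weak} and \ref{thm-mixed}}\label{sec3}

Unless stated otherwise, in Sections \ref{sec3}, \ref{sec4} and \ref{sec6} we assume $1<p<n$ and write $q=q_p$ and $r=r_p$.

\subsection{Summation at the critical exponent}

Let $f$ be bounded with compact support. For $l\ge0$, let $\Q_l$ be the family of maximal dyadic cubes on which the average of $|f|$ exceeds $2^l$, and let $O_l$ be their union. By the dyadic maximal theorem,
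\begin{equation}\label{levels}
\sum_{l\ge0}2^{lp}|O_l|\lesssim\|f\|_p^p .
\end{equation}
Let $g_l$ equal $f$ outside $O_l$, and equal the average of $f$ on each $Q\in\Q_l$. Then $|g_l|\le2^{n+l}$ almost everywhere, and $g_l=f$ for large $l$. The difference $g_{l+1}-g_l$ vanishes outside $O_l$ and has mean zero on each $Q\in\Q_l$. Hence $f=g+b$ almost everywhere, where
\begin{equation}\label{decomp}
g=g_0,\qquad b=2^{n+2}\sum_{l\ge0}2^l\sum_{Q\in\Q_l}a_{l,Q},\qquad|a_{l,Q}|\le\chi_Q,\quad\int a_{l,Q}=0 .
\end{equation}
Moreover, $\|g\|_\infty\le2^n$ and $\|g\|_p\le\|f\|_p$. Set
\[
\mathcal Ub(x,\theta)=\sup_{k_0\in\Z}\Big|\sum_{k\ge k_0}A_kb(x,\theta)\Big| .
\]

\begin{lemma}\label{lem-bad}
If $p<u\le\infty$, then
\[
\big|\{x:\|\mathcal Ub(x,\cdot)\|_{L^{r,u}}>1\}\big|\lesssim\|f\|_p^p .
\]
\end{lemma}

\begin{proof}
The point $(\alpha,\beta)=(p,p/r)$ satisfies $0<\beta<1$ and $\alpha=n-(n-1)\beta$, so it lies in $\Delta$. We prove the lemma, with any fixed positive threshold in place of $1$, for $u>p$ so close to $p$ that $(u,u/r)\in\Delta$. In particular $u<r$. Larger $u$ then follow from the nesting of the Lorentz spaces.

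Let $U_{l,s}$ and $Z_{l,s}$ be the function and the set of Proposition \ref{key} for the atoms $a_{l,Q}$, $Q\in\Q_l$. Put $s_l=s_0+\lceil lp/n\rceil$ and
\[
\mathcal E=\bigcup_{l\ge0}\bigcup_{Q\in\Q_l}B\big(c_Q,2^{s_l+2}\ell(Q)\big)\ \cup\ \bigcup_{l\ge0}\bigcup_{s\ge s_l}Z_{l,s}.
\]
By \eqref{levels}, $|\mathcal E|\lesssim\|f\|_p^p$. Outside $\mathcal E$, the term $A_ka_{l,Q}$ vanishes whenever $2^k<2^{s_l}\ell(Q)$. Therefore, for almost every $(x,\theta)$ with $x\notin\mathcal E$,
\begin{equation}\label{UG}
\mathcal Ub\lesssim\sum_{t\ge0}\sum_{l\ge0}2^lU_{l,s_l+t}\lesssim\sum_{t\ge0}\sum_{i\in\Z}G_{t,i},
\end{equation}
where, with $s=s_l+t$,
\[
G_{t,i}(x,\cdot)=\sum_{l\ge0}h_l\,\chi_{S_l(x)},\qquad h_l=2^{l+i-s},\qquad S_l(x)=\{\theta:U_{l,s}(x,\theta)>2^{i-s}\}.
\]

Fix $t$ and $i$. Since $p<n$, the numbers $h_l\approx2^{i-t}2^{l(1-p/n)}$ grow geometrically. Thus $G_{t,i}\lesssim\sup_lh_l\chi_{S_l}$. As $u/r<1$, it follows that
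\begin{equation}\label{lorentz}
\|G_{t,i}(x,\cdot)\|_{L^{r,u}}^u\lesssim\int_0^\infty y^{u-1}\Big(\sum_{h_l>y}\sigma(S_l(x))\Big)^{u/r}dy\lesssim\sum_lh_l^u\,\sigma(S_l(x))^{u/r}.
\end{equation}
Let $m_l(x)=2^{s(n-1)}\sigma(S_l(x))$. Because $1+(n-1)/r=n/p$,
\[
h_l\,\sigma(S_l(x))^{1/r}=2^{l-sn/p}\,2^im_l(x)^{1/r}\approx2^{-tn/p}\,2^im_l(x)^{1/r}.
\]
Choose $c>0$ so that the points $(u\pm c,u/r\pm c)$ lie in $\Delta$. Proposition \ref{key} with $\lambda=2^i$ gives
\[
|\{x\notin\mathcal E:m_l(x)>\mu\}|\lesssim2^{sn}|O_l|\,2^{-iu-c|i|}\,\mu^{-u/r}\min\{\mu^c,\mu^{-c}\}.
\]
Integrating in $\mu$, we obtain
\[
\int_{\R^n\setminus\mathcal E}\big(2^im_l^{1/r}\big)^u\,dx\lesssim2^{-c|i|}\,2^{sn}|O_l|\approx2^{-c|i|}\,2^{tn}\,2^{lp}|O_l| .
\]
Together with \eqref{lorentz} and \eqref{levels}, this yields
\[
\int_{\R^n\setminus\mathcal E}\|G_{t,i}(x,\cdot)\|_{L^{r,u}}^u\,dx\lesssim2^{-c|i|}\,2^{-tn(u/p-1)}\|f\|_p^p .
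\]
The space $L^{r,u}$ is normable and $u>p$. So \eqref{UG} and Minkowski's inequality give
\[
\int_{\R^n\setminus\mathcal E}\|\mathcal Ub(x,\cdot)\|_{L^{r,u}}^u\,dx\lesssim\|f\|_p^p .
\]
The lemma follows from Chebyshev's inequality and the bound for $|\mathcal E|$.
\end{proof}

\subsection{Proof of Theorem \ref{thm-mixed}}

We first prove (2). By homogeneity, it is enough to show that the sets where the $L^{r,u}$ norms exceed a fixed large constant have measure $\lesssim\|f\|_p^p$.

For $M$ we may assume $f\ge0$. Then $Mf\lesssim\sup_kA_kf\lesssim1+\mathcal Ub$, and Lemma \ref{lem-bad} applies.

Now let $f$ be arbitrary, and put
\[
Wb(x,\theta)=\sup_{\eps>0}\Big|\int_\eps^\infty b(x-t\theta)\frac{dt}t\Big| .
\]
Comparing sharp and smooth truncations gives $Wb\lesssim\mathcal Ub+Mb\lesssim\mathcal Ub+Mf+1$. By Lemma \ref{lem-bad} and the estimate for $M$, there is a constant $C$ with
\begin{equation}\label{Wb}
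\big|\{x:\|Wb(x,\cdot)\|_{L^{r,u}}>C\}\big|\lesssim\|f\|_p^p .
\end{equation}
We have
\[
H^*f(x,\theta)\le H^*g(x,\theta)+Wb(x,\theta)+Wb(x,-\theta).
\]
Fix $r<m<\infty$, so that $L^m(\Sn)\subset L^{r,u}(\Sn)$. The one-dimensional bound for the maximal Hilbert transform and Fubini's theorem give
\[
\|H^*g\|_{L^m(L^m)}^m\lesssim\|g\|_m^m\lesssim\|f\|_p^p .
\]
Chebyshev's inequality and \eqref{Wb} now prove (2).

For (1), let $1<p<\infty$ and $\rho$ be as stated. Choose $1<p_0<\min\{p,n\}$ with $r_{p_0}>\rho$. By (2) with $u=r_{p_0}$, the sublinear operators
\[
f\mapsto\|Mf(x,\cdot)\|_{L^\rho},\qquad f\mapsto\|H^*f(x,\cdot)\|_{L^\rho}
\]
are of weak type $(p_0,p_0)$. By Fubini's theorem they are bounded on $L^m$ for $\max\{p,\rho\}<m<\infty$. The Marcinkiewicz interpolation theorem proves (1). \qed

\subsection{Proof of Theorem \ref{thm-weak}(1)}

Let $\|\Omega\|_{L^\infty\times L^{q,w}}\le1$ and $u=w'>p$. Polar coordinates and H\"older's inequality for Lorentz spaces give
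\[
M_\Omega f(x)\lesssim\|Mf(x,\cdot)\|_{L^{r,u}},\qquad
T_\Omega^*f(x)\le T^*_\Omega g(x)+C\|Wb(x,\cdot)\|_{L^{r,u}} .
\]
The first inequality and Theorem \ref{thm-mixed}(2) settle $M_\Omega$. For $r<m<\infty$ we have $L^{q,w}(\Sn)\subset L^{m'}(\Sn)$. So Theorem \ref{thA} gives
\[
\|T^*_\Omega g\|_m^m\lesssim\|g\|_m^m\lesssim\|f\|_p^p .
\]
With \eqref{Wb} and homogeneity, this proves the weak type estimate for $T_\Omega^*$, and hence for $T_\Omega$. Since $q<p'$, the choice $w=q$ is allowed. \qed

\subsection{Proof of Theorem \ref{thm-weak}(2)}

It suffices to treat $T_\Omega$ and $w=p'$. Fix a smooth function $f_0$ with $\chi_{B(0,1)}\le f_0\le\chi_{B(0,2)}$. For $|x|\ge10$, define the cap
\[
\Gamma(x)=\{\theta\in\Sn:|\theta-x'|\le1/(4|x|)\}.
\]
Then
\begin{equation}\label{bump}
\sigma(\Gamma(x))\approx|x|^{1-n},\qquad\int_0^\infty f_0(x-t\theta)\frac{dt}t\gtrsim\frac1{|x|}\quad\text{for }\theta\in\Gamma(x).
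\end{equation}

Let $K$ be large, and let $z_1,\dots,z_J$ be the points of $\Z^n\cap B(0,K)$. For a small $\delta>0$, set
\[
\delta_i=\delta K^{-2i},\qquad f(y)=\sum_{i=1}^J\delta_i^{-n/p}f_0\Big(\frac{y-z_i}{\delta_i}\Big).
\]
Then $\|f\|_p^p\approx K^n$. Since $p>1$, we can choose $\delta$ so that $\|f\|_1\le1$. The set
\[
G=\{x:|x|<K/2,\ \operatorname{dist}(x,\Z^n)\ge1/4\}
\]
has measure comparable to $K^n$. For $x\in G$, put
\[
A=\sum_i|x-z_i|^{-n}\approx\log K,\qquad c_i=\big(A|x-z_i|^n\big)^{-1/p'},\qquad\Gamma_i=\Gamma\Big(\frac{x-z_i}{\delta_i}\Big).
\]
Write $\sigma_i=\sigma(\Gamma_i)$ and
\[
\omega_x=\sum_ic_i\,\sigma_i^{-1/q}\chi_{\Gamma_i}.
\]
For large $K$ we have $\sigma_{i+1}\le\sigma_i/2$. The averaged decreasing rearrangement of $\omega_x$ satisfies
\[
t^{1/q}\omega_x^{**}(t)\le\sum_ic_i\min\big\{(t/\sigma_i)^{1/q},(\sigma_i/t)^{1/r}\big\}.
\]
By the discrete Young inequality, $\|\omega_x\|_{L^{q,p'}}\lesssim(\sum_ic_i^{p'})^{1/p'}=1$.

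Define $\Omega(x,\cdot)=\omega_x-\int\omega_x\,d\sigma$ for $x\in G$, and $\Omega(x,\cdot)=0$ otherwise. Then $\|\Omega\|_{L^\infty\times L^{q,p'}}\lesssim1$. The support of $f$ is at distance at least $1/8$ from $G$, so the subtracted constant contributes $O(1)$ to $T_\Omega f$. By \eqref{bump}, the contribution of $\omega_x$ is at least a constant times
\[
\sum_ic_i\,\sigma_i^{1/r}\,\frac{\delta_i^{1-n/p}}{|x-z_i|}\approx\sum_ic_i|x-z_i|^{-n/p}=A^{1/p}.
\]
Hence $\|T_\Omega f\|_{L^{p,\infty}}\gtrsim(\log K)^{1/p}\|f\|_p$. Letting $K\to\infty$ completes the proof of Theorem \ref{thm-weak}. \qed

\section{Proof of Theorem \ref{thm-orlicz}}\label{sec4}

For $\omega\in L^1(\Sn)$, regarded as a kernel independent of $x$, write $\omega^0=\omega-\int\omega\,d\sigma$ and
\[
\mathcal S_\omega f=T^*_{\omega^0}f+M_\omega f .
\]
This expression is countably subadditive in $\omega$ for series that converge in $L^1(\Sn)$. For integers $j\ge0$, define
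\[
\mathcal T_jf(x)=\sup\big\{\mathcal S_\omega f(x):\ \|\omega\|_1\le1,\ \|\omega\|_\infty\le2^j\big\}.
\]

\begin{lemma}\label{lem-strong}
For $1<p<n$, we have $\|\mathcal T_jf\|_p\lesssim2^{j/r_p}\|f\|_p$, uniformly in $j$.
\end{lemma}

\begin{proof}
The supremum may be restricted to a countable $L^1$-dense family of functions $\omega$. The maximum over a finite subfamily is attained by a measurable choice of $\omega$, that is, by a variable kernel. Each $\omega$ satisfies $\|\omega\|_{q_p}\le2^{j/r_p}$. Theorem \ref{thm-weak}(1) and monotone convergence give
\[
\|\mathcal T_jf\|_{L^{p,\infty}}\le C_p\,2^{j/r_p}\|f\|_p,\qquad1<p<n .
\]
Since $1/r_p$ is an affine function of $1/p$, the Marcinkiewicz interpolation theorem yields the strong type with the same power of $2^j$.
\end{proof}

Put $F_j=2^{-j/r}\mathcal T_jf$, so that
\begin{equation}\label{Fj}
\sup_j\|F_j\|_p\lesssim\|f\|_p .
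\end{equation}

\subsection{Sufficiency}

Since $\Phi^{-1}$ is increasing and concave, condition \eqref{dini} is equivalent to
\[
\sum_{j\ge0}\gamma_j^p<\infty,\qquad\text{where }\gamma_j=2^{-j/q}\,\Phi^{-1}(2^{j+1}).
\]
Fix $x$, and suppose that $\omega=\Omega(x,\cdot)$ satisfies $\int\Phi(|\omega|)\,d\sigma\le1$. Let
\[
S_0=\{\Phi(|\omega|)\le2\},\qquad S_j=\{2^j<\Phi(|\omega|)\le2^{j+1}\},\quad j\ge1 .
\]
We omit the sets of measure zero. For each remaining $j$ there is an integer $i_j\ge0$ with
\[
2^{-j-i_j-1}<\sigma(S_j)\le2^{-j-i_j},
\]
and $\sum_j2^{-i_j}\le2\sum_j2^j\sigma(S_j)\le4$.

The function $\omega\chi_{S_j}$ is $2^{-j-i_j}\Phi^{-1}(2^{j+1})$ times a function that is allowed in the definition of $\mathcal T_{j+i_j}$. By subadditivity and H\"older's inequality,
\[
\mathcal S_\omega f(x)\le\sum_j\gamma_j\,2^{-i_j/q}F_{j+i_j}(x)
\le4^{1/p'}\Big(\sum_{i,j\ge0}\gamma_j^p\,2^{-ip(1/q-1/p')}F_{j+i}(x)^p\Big)^{1/p}.
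\]
The last expression does not depend on $\omega$. Since $q<p'$, \eqref{Fj} shows that its $L^p$ norm is $\lesssim(\sum_j\gamma_j^p)^{1/p}\|f\|_p$. This proves the sufficiency for all three operators.

\subsection{Necessity}

Let $f_0$ and $\Gamma(x)$ be as in \eqref{bump}. Given a measurable function $h\ge0$, define the odd kernel
\begin{equation}\label{testkernel}
\Omega(x,\theta)=h(x)\big(\chi_{\Gamma(x)}(\theta)-\chi_{\Gamma(x)}(-\theta)\big)\quad\text{for }|x|\ge10,
\end{equation}
and set $\Omega(x,\cdot)=0$ for $|x|<10$. If $-\theta\in\Gamma(x)$, the ray $\{x-t\theta:t>0\}$ misses the support of $f_0$. Hence
\begin{equation}\label{lower}
\min\{T_\Omega f_0(x),M_\Omega f_0(x)\}\gtrsim h(x)|x|^{-n},\qquad|x|\ge10 .
\end{equation}
Take $h(x)=\Phi^{-1}\big(1/(2\sigma(\Gamma(x)))\big)\approx\Phi^{-1}(|x|^{n-1})$. Then $\|\Omega\|_{L^\infty\times L^\Phi}\le1$. If $L^\Phi$ is $p$-admissible for one of the three operators, \eqref{lower} forces
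\[
\int_{10}^\infty\big(\Phi^{-1}(R^{n-1})\,R^{-n/p'}\big)^p\,\frac{dR}R<\infty .
\]
The substitution $t=R^{n-1}$ gives \eqref{dini}.

Finally, if $\Phi(t)\approx t^q(\log t)^a$ for large $t$, then $t^{-1/q}\Phi^{-1}(t)\approx(\log t)^{-a/q}$. So \eqref{dini} holds exactly when $a>q/p$. \qed

\section{Proof of Theorem \ref{thm-range}}\label{sec5}

In this section $q$ is the exponent in the theorem, and we may assume $q<\infty$. For $1<p<n$, the assertion is Theorem \ref{thm-orlicz} with $\Phi(t)=t^q$.

Let $p\ge n$ and $q>1$. Since $q_{p_0}\to1$ as $p_0\to n$, there is $1<p_0<n$ with $q_{p_0}<q$. Then $L^q(\Sn)$ is $p_0$-admissible. By Theorem \ref{thA}, it is also $m$-admissible for $T_\Omega^*$ when $\max\{p,q'\}<m<\infty$. The operator $M_\Omega$ is bounded on $L^\infty$. Interpolation gives the estimate on $L^p$.

It remains to exclude $q=1$ for $p\ge n$. By \cite{WeZ65}, there is an integrable kernel independent of $x$ for which $T_\Omega$ is unbounded on $L^2$, and hence on every $L^p$.

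For $M_\Omega$, consider a $\delta$-tube centered at $x$ with direction $e$. Its part within distance $2\delta$ of $x$ is controlled by the average over a ball. Its part at distance comparable to $2^{-j}\ge\delta$ lies in a double cone about $e$ of aperture $O(2^j\delta)$. Summing over $j$, we get
\begin{equation}\label{Nik}
N_\delta f(x)\lesssim\sup\big\{M_\omega f(x):\ \|\omega\|_1\le1,\ \|\omega\|_\infty\le\delta^{1-n}\big\}.
\end{equation}
As in Lemma \ref{lem-strong}, the supremum can be linearized by variable kernels. If $L^1(\Sn)$ were $p$-admissible for $M_\Omega$, then $N_\delta$ would be bounded on $L^p$ uniformly in $\delta$. Besicovitch's construction shows that this is false for every $p<\infty$; see \cite[Chapter X]{Ste93}. \qed

\begin{remark}\label{rem-converse}
The kernels in \eqref{Nik} satisfy $\|\omega\|_q\le\delta^{-(n-1)/q'}$. Thus Theorem \ref{thm-range} for $M_\Omega$, with $p=n$ and $q\to1$, gives back the Nikodym estimate. In each dimension, Theorem \ref{thm-range} is therefore equivalent to Theorem \ref{thC}.
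\end{remark}

\section{Proof of Theorem \ref{thm-block}}\label{sec6}

For the sufficiency we may assume $q<\tau<\infty$, since an $\infty$-block is a $\tau$-block. Let $a$ be a $\tau$-block on a cap $B$ with $2^{-j-1}<\sigma(B)\le2^{-j}$. Let $a^{(0)}$ be the part of $a$ where $|a|\le2^j$. For $i\ge1$, let $a^{(i)}$ be the part where $2^{j+i-1}<|a|\le2^{j+i}$. Then
\[
\|a^{(i)}\|_1\lesssim2^{-i(\tau-1)},\qquad\|a^{(i)}\|_\infty\le2^{-i(\tau-1)}2^{j+i\tau}.
\]
In the notation of Section \ref{sec4},
\[
\mathcal S_af\lesssim\sum_{i\ge0}2^{-i(\tau-1)}\mathcal T_{j+\lceil i\tau\rceil}f\lesssim2^{j/r}\widetilde F_j,\qquad
\widetilde F_j=\sum_{i\ge0}2^{-i(\tau/q-1)}F_{j+\lceil i\tau\rceil}.
\]
Since $\tau>q$, \eqref{Fj} gives $\sup_j\|\widetilde F_j\|_p\lesssim\|f\|_p$. Summing over a block decomposition, we find that every $\omega$ in the unit ball of $B_\tau^{\kappa,v}(\Sn)$ satisfies
\[
\mathcal S_\omega f\lesssim\sup_{j\ge0}\,2^{j(1/r-\kappa)}(1+j)^{-v}\widetilde F_j .
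\]
The right side does not depend on $\omega$. Its $L^p$ norm is $\lesssim\|f\|_p$ provided that
\[
\sum_{j\ge0}2^{jp(1/r-\kappa)}(1+j)^{-vp}<\infty ,
\]
which is the condition in the theorem.

For the necessity, use the kernel \eqref{testkernel} with
\[
h(x)=|x|^{(n-1)(1-\kappa)}(\log|x|)^{-v}.
\]
For each $x$ it is a combination of two $\infty$-blocks, and $\|\Omega\|_{L^\infty\times B_\tau^{\kappa,v}}\lesssim1$. By \eqref{lower}, admissibility forces
\[
|x|^{-1-(n-1)\kappa}(\log|x|)^{-v}\in L^p(\{|x|\ge10\}).
\]
Since $1+(n-1)/r=n/p$, this means that $\kappa>1/r$, or that $\kappa=1/r$ and $v>1/p$. \qed

\end{document}
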